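# Gluing of non-collapsed RCD spaces and mean convexity of their boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the gluing conjecture of Kapovitch, Ketterer and Sturm: if two non-collapsed $\mathrm{RCD}(K,n)$ spaces are glued along an intrinsic isometry of their boundaries, the result is a non-collapsed $\mathrm{RCD}(K,n)$ space whenever it is complete. Completeness is necessary, and it is automatic for compact boundaries and for doubles. For the proof we show that the boundary of every non-collapsed RCD space is Laplace mean convex, satisfies a Reilly inequality, and is locally quasiconvex. One application is Kasue's splitting theorem for non-collapsed RCD spaces with disconnected boundary.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Mean convexity of the boundary. 4. The Reilly inequality. 5. Quasiconvexity of the boundary. 6. Gluing.

## 1. Introduction

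Perelman proved that doubling an Alexandrov space along its boundary preserves the lower curvature bound [Per]. Petrunin extended this to two different spaces whose boundaries are intrinsically isometric [Pet97]. De Philippis and Gigli asked whether Petrunin's theorem holds for non-collapsed RCD spaces [DPG18], and Kapovitch, Ketterer and Sturm conjectured that it does [KKS20, Conjecture 1.6].

The conjecture is known for smooth manifolds (see [PS20, Ket23] and the references there) and for RCD spaces that are also Alexandrov spaces [KKS20]. In the second case the proof starts from the regularity of the glued space given by Petrunin's theorem. In general no such information is available. The recent article [PPV26] studies necessary conditions for doubles and records that even this special case is open.

In this article we settle the conjecture. Throughout, $n\ge2$, and an $\mathrm{ncRCD}(K,n)$ space is an $\mathrm{RCD}(K,n)$ space $(X,\mathsf d,\mathfrak m)$ with $\mathfrak m=\mathcal H^n$. Its boundary $\partial X$ is the closure of the top singular stratum $\mathcal S^{n-1}\setminus\mathcal S^{n-2}$. The induced length distance on $\partial X$, with values in $[0,\infty]$, is denoted $\mathsf d_{\partial X}$.

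**Theorem 1.1.** *Let $X_0,X_1$ be $\mathrm{ncRCD}(K,n)$ spaces and let $\Sigma_i\subset\partial X_i$ be non-empty unions of connected components. Let $\mathcal I:\Sigma_0\to\Sigma_1$ be a bijection that preserves the induced length distances. Equip $Z=X_0\cup_{\mathcal I}X_1$ with the quotient distance. If $Z$ is complete, then $(Z,\mathsf d_Z,\mathcal H^n)$ is an $\mathrm{ncRCD}(K,n)$ space.*

*In particular the conclusion holds if $\Sigma_0$ is compact, and it holds for every double.*

*Remark 1.2.* RCD spaces are complete by definition, but $Z$ need not be. Let $X_0=X_1$ be the convex set $\{|x|\le1,\ x^2+y^2\ge4\}$ in the hyperbolic upper half-plane, and let $\mathcal I$ be a non-trivial translation of its boundary line. A curve made of horocyclic arcs then spirals into the cusp with finite length.

The proof rests on three results about a single $\mathrm{ncRCD}(K,n)$ space $X$ with non-empty boundary. We write
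$$\Sigma=\partial X,\qquad \sigma=\mathcal H^{n-1}|_\Sigma,\qquad \rho=\mathsf d(\cdot,\Sigma).$$

**Theorem 1.3.** *The measure $\sigma$ is locally Ahlfors regular on $\Sigma$, and $\mathbf\Delta\rho\le\sigma-K\rho\,\mathfrak m$ on $X$.*

This answers [BNS22, Open Question 7.3]. By Riccati comparison along the rays of $\rho$ (see [PPV26, Theorem 5.3]), it implies that $\partial X$ has Laplace mean curvature bounded from below by $0$ in the sense of Ketterer [Ket21].

For $\psi\in\mathrm{Lip}_c(X)$ we set
$$\mathcal R_\psi(f)=\int_{X\setminus\Sigma}\Big[\psi\big(|\mathrm{Hess}f|^2-(\Delta f)^2+K|\nabla f|^2\big)+\mathrm{Hess}f(\nabla f,\nabla\psi)-\Delta f\,\langle\nabla f,\nabla\psi\rangle\Big]d\mathfrak m .$$
The next theorem is a nonsmooth version of Reilly's formula [Rei77]. The function $a$ plays the role of the outer normal derivative, and $\nabla_\Sigma$ is the gradient on the rectifiable set $\Sigma$.

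**Theorem 1.4.** *Let $f\in W^{1,2}(X)$ satisfy $\mathbf\Delta f=G\,\mathfrak m-a\,\sigma$ with $G\in L^2\cap L^\infty$ and $a\in\mathrm{Lip}_c(\Sigma)$. Then $|\mathrm{Hess}f|\in L^2_{loc}(X)$ and $|\nabla f|\in W^{1,2}_{loc}(X)$. The trace of $|\nabla f|$ on $\Sigma$ is $(a^2+|\nabla_\Sigma f|^2)^{1/2}$, and for $0\le\psi\in\mathrm{Lip}_c(X)$*
$$\mathcal R_\psi(f)\le\int_\Sigma\langle\nabla_\Sigma f,\,2\psi\nabla_\Sigma a+a\nabla_\Sigma\psi\rangle\,d\sigma. \tag{1.1}$$

**Theorem 1.5.** *For every compact $F\subset\Sigma$ there is $C$ such that $\mathsf d_{\partial X}(x,y)\le C\,\mathsf d(x,y)$ for all $x,y\in F$ with $\mathsf d(x,y)\le1/C$.*

Theorem 1.5 implies that the right side of (1.1) depends only on the intrinsic geometry of $\Sigma$. On a glued space the contributions of the two sides therefore cancel, and Bochner's inequality remains.

Ketterer [Ket21] extended Kasue's splitting theorem [Kas83] to Laplace mean convex open subsets of RCD spaces, equipped with their intrinsic distance. Theorem 1.1 gives the following version for the space itself.

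**Corollary 1.6.** *Let $X$ be $\mathrm{ncRCD}(0,n)$. If $\partial X$ is disconnected and has a compact component, then $X$ is isomorphic to $[0,D]\times Y$ for some $D>0$ and some $\mathrm{RCD}(0,n-1)$ space $Y$.*

Section 2 collects background. In Section 3 we prove Theorem 1.3 through a gradient estimate for the Dirichlet problem. In Section 4 we prove Theorem 1.4 by spreading $a\sigma$ over a thin layer and absorbing the error with a Hardy inequality along the rays of $\rho$. Section 5 contains the proof of Theorem 1.5, and Section 6 the proofs of Theorem 1.1 and Corollary 1.6.

## 2. Preliminaries

Let $X$ be $\mathrm{ncRCD}(K,n)$. Integrals without a specified measure are taken with respect to $\mathfrak m$, and $(F)_B$ is the mean of $F$ over $B$.

### 2.1. Calculus

On an open set $\Omega$, the equation $\mathbf\Delta v=\mu$ means $-\int\langle\nabla v,\nabla\varphi\rangle=\int\varphi\,d\mu$ for all $\varphi\in\mathrm{Lip}_c(\Omega)$. If $\Omega$ meets $\Sigma$, this includes a Neumann condition. We write $\mathcal D(\Omega)$ for the functions in $\mathrm{Lip}_c(\Omega)$ with bounded Laplacian.

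We freely use the following standard facts:

- the doubling, Poincaré, Caccioppoli and Harnack inequalities [BB11], and the Sobolev-to-Lipschitz property;
- the local Lipschitz estimate for functions with bounded Laplacian [Jia14];
- the Gaussian bounds for the heat kernel and its gradient [JLZ16];
- for compact $F$ and $r\le1$, the existence of a cut-off $\chi\in\mathcal D(B_{2r}(F))$ with $\chi=1$ on $B_r(F)$ and $r|\nabla\chi|+r^2|\Delta\chi|\le C$ [MN19].

The tangent module has dimension $n$, and $\operatorname{tr}\mathrm{Hess}\,v=\Delta v$ [Han18, DPG18]. Bochner's inequality [Sav14, Gig18] gives
$$\mathcal R_\psi(v)\le0\qquad\text{for } v\in D(\Delta),\ 0\le\psi\in\mathrm{Lip}_c(X). \tag{2.1}$$
On an open set where $v$ is locally Lipschitz and $\Delta v\in W^{1,2}_{loc}$, it gives
$$\tfrac12\mathbf\Delta|\nabla v|^2\ge\big(|\mathrm{Hess}\,v|^2+\langle\nabla v,\nabla\Delta v\rangle+K|\nabla v|^2\big)\mathfrak m. \tag{2.2}$$
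Moreover $|\nabla|\nabla v||\le|\mathrm{Hess}\,v|$. For locally bounded $F$ and locally bounded $0\le z\in W^{1,2}_{loc}$, testing with $\varphi/(z+\iota)$ and letting $\iota\downarrow0$ shows
$$\tfrac12\mathbf\Delta z^2\ge|\nabla z|^2+zF\quad\Longrightarrow\quad\mathbf\Delta z\ge F\,1_{\{z>0\}}. \tag{2.3}$$

**Lemma 2.1.** *Let $0\le w\in L^1(B_R)$ satisfy $\int w\Delta\varphi\ge0$ for all $0\le\varphi\in\mathcal D(B_R)$. Then $w\le C\|w\|_{L^1}$ on $B_{R/4}$, with $C$ independent of $w$.*

*Proof.* Take a cut-off $\chi\in\mathcal D(B_R)$ equal to $1$ on $B_{R/2}$, and take $0\le\phi\in C_c(B_{R/4})$. Test with $\chi P_t\phi$, where $P_t$ is the heat flow. The Gaussian bounds give $\frac d{dt}\int w\chi P_t\phi\ge-C\|w\|_1\|\phi\|_1$ for $t\le1$. Integrate over $(0,1)$. ∎

### 2.2. Convergence

Let $V(x,r)$ be the Bishop–Gromov volume ratio. It is non-increasing in $r$, and the density $\Theta(x)=V(x,0+)$ is lower semicontinuous. Pointed $\mathrm{ncRCD}(K,n)$ spaces with a lower volume bound form a compact class, and their measures converge along convergent sequences [DPG18].

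If $K=0$ and $V(x,\cdot)$ is constant, then $X$ is a metric cone with vertex $x$ [DPG16]. The vertices of a cone form the Euclidean factor of a splitting $\mathbb R^k\times C$ [CN13, ABS19].

We use the convergence theory for functions from [AH18]. Sequences bounded in $W^{1,2}$ on a ball subconverge strongly in $L^2$. If their Laplacians are also bounded in $L^2$, they subconverge strongly in $W^{1,2}$ on smaller balls. Lipschitz test functions on the limit can be approximated strongly, so weak equations pass to the limit. A harmonic function on a ball in the limit is, on smaller balls, a limit of harmonic functions.

### 2.3. The boundary

A point of $\Sigma$ is called *regular* if its tangent cone is unique and equal to $\mathbb R^n_+$.

**Theorem 2.2** ([BNS22, Sections 1.2–1.4 and 8]).

1. *$\Sigma$ is $(n-1)$-rectifiable. Regular points are dense in $\Sigma$ and have full $\sigma$-measure. For $s\le r\le1$ we have $\sigma(B_r(x))\le Cr^{n-1}$ and $\mathfrak m(B_r(x)\cap\{\rho<s\})\le Csr^{n-1}$, where $C$ depends only on $n$ and lower bounds for $K$ and $\mathfrak m(B_1(x))$.*
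2. *The boundary measures converge weakly under non-collapsed convergence.*
3. *If $p_j\in\partial X_j$, $K_j\to0$ and $V(p_j,R)\to\frac12$ for all $R$, then $(X_j,p_j)\to(\mathbb R^n_+,0)$. Moreover $\sigma_j(B_r(q))/(\omega_{n-1}r^{n-1})\to1$, uniformly in $q\in\partial X_j\cap B_1(p_j)$ and $r<1$.*

**Lemma 2.3.** *Let $\omega$ be a measure on a ball $B_1$ with $\omega(B_s(x))\le Ls^{n-1}$ for all $x$ and $s$. Let $v\in W^{1,2}(B_3)$, and put $v^*(x)=\sup_{s\le1}(v^2)_{B_s(x)}^{1/2}$ and $p_*=\frac{2n}{n-1}$. Then $\omega$-a.e. point is an $L^2$-Lebesgue point of $v$, and for every $\iota>0$*
$$\|v^*\|_{L^{p_*}(\omega)}\le C\|v\|_{W^{1,2}},\qquad \|v\|_{L^2(\omega)}\le\iota\|\nabla v\|_2+C_\iota\|v\|_2 .$$
*The constants depend on the space only through $n$ and lower bounds for $K$ and $\mathfrak m(B_1)$.*

*Proof.* Let $g_s(x)=s\,(|\nabla v|^2)_{B_{2s}(x)}^{1/2}$. We have $\|g_s\|_\infty\le Cs^{1-n/2}\|\nabla v\|_2$, and Fubini's theorem gives $\|g_s\|_{L^2(\omega)}\le Cs^{1/2}\|\nabla v\|_2$. Hence $\|g_s\|_{L^{p_*}(\omega)}\le Cs^{1/(2n)}\|\nabla v\|_2$. Now sum the Poincaré inequality over dyadic radii. For the second estimate, start the sum at a small radius. ∎

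Traces are always understood in the sense of this lemma.

We call an open set $\Omega$ *thick* if for every compact $F\subset\Omega\cap\Sigma$ there is $c>0$ with $\sigma(B_r(p))\ge cr^{n-1}$ for all $p\in F$ and $r\le c$. In a thick set, the rescaled Lemma 2.3 bounds the relative capacity of $\Sigma\cap B_r(p)$ from below. The Wiener estimate [BB11, Chapter 11] therefore applies. A non-negative subharmonic function $f$ on $B_r(p)\setminus\Sigma$ with zero Sobolev boundary values on $\Sigma$ satisfies
$$\sup_{B_s(p)}f\le C(s/r)^{\beta_0}\sup_{B_r(p)}f,\qquad s\le r, \tag{2.4}$$
with $C$ and $\beta_0>0$ uniform for $p\in F$ and small $r$. By Theorem 2.2(2), uniformly thick boundaries also converge in the local Hausdorff sense.

### 2.4. Thin layers

Put
$$\delta_r=r^{-1}1_{\{\rho<r\}},\qquad\tau_r=\min\{\rho/r,1\},\qquad N=\nabla\rho,\qquad Nv=\langle\nabla v,N\rangle,$$
and write $\langle\nabla v,\nabla w\rangle^T=\langle\nabla v,\nabla w\rangle-Nv\,Nw$.

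Let $F$ be an integrable function with compact support in a thick set, and let $\Lambda\ge2$. For small $r$ define
$$[F]_r(p)=\int F(x)\,\delta_r(x)\,\frac{(\Lambda r-\mathsf d(x,p))_+}{\int(\Lambda r-\mathsf d(x,q))_+\,d\sigma(q)}\,d\mathfrak m(x).$$
Then
$$\int F\delta_r=\int[F]_r\,d\sigma,\qquad|[F]_r(p)|\le C_\Lambda\,(|F|)_{B_{\Lambda r}(p)}. \tag{2.5}$$

Blow up at a regular point $p$ with scales $r\to0$. Then $\rho/r\to x_n$ locally uniformly. The convergence is strong in $W^{1,2}_{loc}$ because all the gradients have norm one. If $F$ converges weakly in $L^2_{loc}$ to $F_\infty$, Theorem 2.2(2) gives
$$[F]_r(p)\to\int_{\{0<x_n<1\}}F_\infty W_\Lambda\,dx. \tag{2.6}$$
Here $x=(x',x_n)$, and for each $x_n$ the Euclidean kernel $W_\Lambda$ satisfies $\int W_\Lambda\,dx'=1$ and $\int|\nabla'W_\Lambda|\,dx'\le C/\Lambda$.

**Lemma 2.4.** *In a thick set, $\delta_r\mathfrak m\rightharpoonup\sigma$. If $v$ has locally bounded Laplacian there, then $|Nv|\,\delta_r\to0$ in $L^1_{loc}$.*

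*Proof.* Both claims follow from (2.5), (2.6) and dominated convergence. For the second, note that every blow-up of $v$ at a regular point is a Lipschitz harmonic function on $\mathbb R^n_+$ with the Neumann condition. By Liouville's theorem it does not depend on $x_n$. ∎

### 2.5. 1D localisation

Up to a null set, $X$ is the disjoint union of unit speed geodesics $\gamma_\alpha:(0,\ell_\alpha)\to X$, $\alpha\in Q$, with $\rho(\gamma_\alpha(s))=s$. By [CM20] (see also [Ket21, Section 3]),
$$\mathfrak m=\int_Q(\gamma_\alpha)_\#(h_\alpha\,ds)\,d\mathfrak q,\qquad\mathbf\Delta\rho|_{X\setminus\Sigma}=\int_Q(\gamma_\alpha)_\#Dh_\alpha\,d\mathfrak q. \tag{2.7}$$
The density $h_\alpha$ is positive and locally Lipschitz on $(0,\ell_\alpha)$, and is extended by zero beyond $\ell_\alpha$. The measure $Dh_\alpha$ is its distributional derivative on $(0,\infty)$, including the jump at $\ell_\alpha$.

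For $v\in D(\Delta)$ and a.e. $\alpha$, the function $v\circ\gamma_\alpha$ is in $W^{2,2}_{loc}(0,\ell_\alpha)$, and
$$(v\circ\gamma_\alpha)'=Nv,\qquad(v\circ\gamma_\alpha)''=\mathrm{Hess}\,v(N,N). \tag{2.8}$$
To see this, take a bounded family of ray segments on which $h_\alpha$ is bounded away from $0$ and $\infty$. Translation along these segments is an optimal geodesic test plan with velocity a constant multiple of $N$. Then (2.8) is the first and second order differentiation formula along such plans [GT21, Theorems 1.1 and 1.2].

## 3. Mean convexity of the boundary

### 3.1. Almost flat boundary points

**Proposition 3.1.** *There is $\epsilon_0=\epsilon_0(n)>0$ with the following property. Let $p_0\in\Sigma$ with $\Theta(p_0)>\frac12-\epsilon_0$, and let $\lambda>|K|$. Let $f\ge0$ be a continuous $W^{1,2}$ function near $p_0$, with $f=0$ on $\Sigma$ and $\Delta f=\lambda f$ off $\Sigma$. Then, on a neighbourhood of $p_0$ in $X$, the function $z=|\nabla f|$ is in $W^{1,2}$ and $\mathbf\Delta z\ge(K+\lambda)z$.*

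On a smooth boundary, the inner normal derivative of $\log|\nabla f|$ is the mean curvature. The same holds for $\frac12\log\det\langle\nabla u_i,\nabla u_j\rangle$ if $u_1,\dots,u_{n-1}$ satisfy the Neumann condition, and the sign of this second derivative is given by (2.2). We compare the two quantities at distance $r$ from $\Sigma$, and show that the error is quadratic and can be absorbed.

We rescale so that $\lambda=1$, and assume that $f$ does not vanish identically near $p_0$. In this subsection $C$ and $c_1$ depend only on $n$, while $C'$ and $o(1)$ may depend on all the data. Latin indices run up to $n-1$, Greek indices up to $n$, and repeated indices are summed.

Given harmonic functions $u_1,\dots,u_{n-1}$ near $p_0$, put
$$U=(u_1,\dots,u_{n-1},f),\qquad A_{\alpha\beta}=\langle\nabla U_\alpha,\nabla U_\beta\rangle,\qquad A'=(A_{ij}).$$
A matrix is *block diagonal* if its $(i,n)$ and $(n,i)$ entries vanish. Let $\bar A_{p,r}$ be the mean of $\operatorname{diag}(A',|\nabla f|^2)$ over $B_r(p)$, and let $c_{p,r}^2$ be its last entry. To *normalise at $(p,r)$* means to replace $U$ by $\bar A_{p,r}^{-1/2}(U-U(p))$.

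The first lemma is a variant of the transformation theorem of [CJN21, BNS22].

**Lemma 3.2.** *Given $\epsilon>0$, the following holds if $\epsilon_0$ is small. There are $r_0<\epsilon$ and harmonic functions $u_i$ on $B_{4r_0}(p_0)$ such that $\bar A_{p,r}$ is invertible for all $p\in\Sigma\cap B_{r_0}(p_0)$ and $r\le r_0$. After normalising at $(p,r)$:*

1. *$U/r$ is an $\epsilon$-Gromov–Hausdorff approximation from $(B_{2r}(p),\mathsf d/r)$ to the half ball $B_2^+$, and $|f-\rho|\le\epsilon r$ on $B_{2r}(p)$;*
2. *$(|A-I|^2)_{B_{2r}(p)}\le\epsilon^2$.*

*Proof.* By Bishop–Gromov and Theorem 2.2(3), all small balls centred on $\Sigma$ near $p_0$ are, after rescaling, $\omega$-close to half balls, where $\omega\to0$ as $\epsilon_0\to0$. Moreover (2.4) holds there with dimensional constants. Each compactness argument below refers to a sequence of examples with $\epsilon_0\to0$ and radii tending to zero.

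Let $M(r)=\sup_{B_r(p_0)}f$. Harnack chains give $M(r)\ge r^L/C'$ with $L=L(n)$. Hence there are arbitrarily small $r_1$ with $M(Rr_1)\le R^{L+1}M(r_1)$ for $1\le R\le1/\epsilon_0$. At scale $r_1$, every limit of $f/M(r_1)$ is a non-negative harmonic function on $\mathbb R^n_+$ with zero boundary values and supremum $1$ on $B_1^+$. So it is $x_n$. Choose harmonic $u_i$ approximating $x_i$ at this scale.

Fix a small $\epsilon'>0$. Say that $(p,r)$ is *flat* if there is a block diagonal $T$ with $T_{nn}>0$ such that $T(U-U(p))/r$ is within $\epsilon'$ of a pointed $\omega$-approximation $B_{10r}(p)\to B^+_{10}$. We have just seen that $(p_0,r_1)$ is flat.

We claim that there is $\vartheta=\vartheta(n)$ such that flatness of $(p,r)$ implies flatness of $(q,\vartheta r)$ for all $q\in\Sigma\cap B_r(p)$, with a new matrix $T'$ for which $T'T^{-1}$ is $C\epsilon'$-close to an orthogonal matrix. Indeed, a limit map $U_\infty$ is $\epsilon'$-close to the identity. It extends harmonically by even reflection of its first $n-1$ components and odd reflection of the last. Thus $D=DU_\infty(q)$ is block diagonal, $|D-I|\le C\epsilon'$, and
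$$|D^{-1}(U_\infty(x)-U_\infty(q))-(x-q)|\le C\epsilon'|x-q|^2 .$$
For small $\vartheta$ this proves the claim. By induction, $(q,\vartheta^jr_1)$ is flat for all $q\in\Sigma\cap B_{r_1}(p_0)$ and $j\ge1$.

At a flat pair, replace $U$ by $TU$. The claim and the gradient estimate give $|\nabla u_i|\le C$ and $|\nabla f|\le C(r/\rho)^{C\epsilon'}$ on $B_{r/2}(p)$. By Theorem 2.2(1), $|A|^2$ is uniformly integrable there. Strong convergence away from $\Sigma$ now gives $(|A-I|^2)_{B_{r/2}(p)}\le C\epsilon'^2$. The lemma follows, at all intermediate radii as well, if $\epsilon'\ll\epsilon$. ∎

By (2.2), the matrix-valued measure $\mu=\frac12\mathbf\Delta A'+A'\mathfrak m$ dominates $\langle\mathrm{Hess}\,u_i,\mathrm{Hess}\,u_j\rangle\mathfrak m$. In particular it is positive semidefinite, also on $\Sigma$. Fix $\theta\in(0,\frac1{100})$. After normalising at $(p,r)$, define
$$e(p,r)=(|A-I|^2)_{B_r(p)},\qquad k(p,r)=r^{2-n}\operatorname{tr}\mu(B_r(p)),$$
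$$h(p,r)=r^{2-n}\int_{B_r(p)\cap\{\rho>\theta^3r\}}|\mathrm{Hess}f|^2 .$$

We record some consequences of Lemma 3.2.

- For fixed $\theta$, the numbers $e,k,h$ tend to zero with $\epsilon$. For $k$ and $h$ this follows by testing $\mathbf\Delta(A_{\alpha\alpha}-1)$, for each $\alpha$, with a cut-off.
- In the normalisation at $(p,r)$, we have $|\nabla u_i|\le C$ and $|\nabla f|\le Cr/\rho$ on $B_r(p)$.
- In the same normalisation, $\bar A_{q,s}$ is as close to $I$ as we wish for $q\in B_r(p)$ and $\theta^2r\le s\le r$.
- Consequently, for the original $f$, we may assume $c_{p,r}^2\le C'r^{-1/4}$.

**Lemma 3.3.** *Given $\theta$ and $\iota>0$, the following holds if $\epsilon$ is small. For $p\in\Sigma\cap B_{r_0/2}(p_0)$ and $r\le r_0$,*
$$e(p,\theta r)\le C\theta^2e(p,r)+\frac{C\theta}{(\theta r)^{n-1}}\int_{B_{2\theta r}(p)}e(q,\theta^2r)\,d\sigma(q)+\iota\big(k(p,r)+h(p,r)+r^2\big).$$

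*Proof.* Normalise at $(p,r)$ and rescale $B_r(p)$ to $B_1$, so that $\Delta f=r^2f$. We first show that there is a constant block diagonal matrix $M$ with
$$\theta^{-n}\int_{B_{3\theta}\cap\{\rho>\theta^2/4\}}|A-M|^2\le C\theta^2e+\iota(k+h+r^2). \tag{3.1}$$

Suppose this fails along a sequence with $\epsilon\to0$. Put $\eta^2=e+k+h+r^2$, so $\eta\to0$. Along a subsequence, $e/\eta^2\to t\in[0,1]$, and $(A-I)/\eta$ converges weakly to some $E\in L^2(B_1^+)$ with $\|E\|_2^2\le Ct$. The convergence is strong on compact subsets of $\{x_n>\theta^3\}$, because $k+h$ controls $\nabla A$ there.

The block $(A'-I)/\eta$ is bounded in $W^{1,2}(B_1)$, and its Laplacian has mass $O(\eta)$. Hence its limit $E'$ is harmonic and satisfies the Neumann condition.

Put $\hat E=E-\frac12(\operatorname{tr}E)I$. Since the trace of the Hessian is the Laplacian,
$$\langle\nabla U_\beta,\nabla A_{\alpha\beta}\rangle-\tfrac12\langle\nabla U_\alpha,\nabla A_{\beta\beta}\rangle=\mathrm{Hess}\,U_\alpha(\nabla U_\beta,\nabla U_\beta)=\Delta U_\alpha+O(|A-I||\mathrm{Hess}\,U|).$$
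Divide by $\eta$ and integrate by parts. Away from $\Sigma$ we have $\mathrm{Hess}\,U\to0$ in $L^2_{loc}$, so $\partial_\beta\hat E_{\alpha\beta}=0$ in the open half ball. Since $\hat E\in L^2$, it follows that
$$\int_{B_1^+}\hat E_{\alpha\beta}\,\partial_\beta\Phi\,dx=0 \tag{3.2}$$
for all $\Phi\in C_c^\infty(B_1^{\mathbb R^n})$ that vanish on $\{x_n=0\}$.

Let $\Xi$ be such a test function. Test the equation of $u_i$ with $(\partial_n\Xi)\circ U$. Test the equation of $f$ with $(\partial_i\Xi)\circ U$, which vanishes on $\Sigma$. Subtracting gives
$$\int\big[A_{i\beta}\,(\partial_\beta\partial_n\Xi)\circ U-A_{n\beta}\,(\partial_\beta\partial_i\Xi)\circ U\big]=O(r^2).$$
Multiples of $I$ do not contribute to the integrand. Dividing by $\eta$, passing to the limit and using (3.2) for $\partial_i\Xi$, we obtain $\int\hat E_{i\beta}\partial_\beta\partial_n\Xi\,dx=0$. Take $\Xi=x_n\Phi$ with $\Phi$ arbitrary. Then $\partial_n\Xi-\Phi$ vanishes on $\{x_n=0\}$. Hence, for $\alpha<n$, (3.2) holds for every $\Phi\in C_c^\infty(B_1^{\mathbb R^n})$.

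Extend $E'$ and $E_{nn}$ evenly and $E_{in}$ oddly. By what we have shown, $\hat E$ is divergence free in the whole ball:
$$\partial_nE_{in}-\tfrac12\partial_iE_{nn}=\tfrac12\partial_i\operatorname{tr}E'-\partial_jE_{ij},\qquad\partial_iE_{in}+\tfrac12\partial_nE_{nn}=\tfrac12\partial_n\operatorname{tr}E'.$$
These equations express $\Delta E_{nn}$ through second derivatives of the harmonic matrix $E'$. So $E_{nn}$ is smooth. Then $\partial_nE_{in}$ is smooth, and so is the odd function $E_{in}$. Thus $\|E\|_{C^1(B_{1/2})}^2\le Ct$, and $E(0)$ is block diagonal.

Take $M=I+\eta E(0)$. After division by $\eta^2$, the left side of (3.1) tends to at most $C_0(n)\theta^2t$, and the right side tends to $C\theta^2t+\iota(1-t)$. For $C=2C_0$ this is a contradiction. So (3.1) holds.

For $q\in\Sigma\cap B_{2\theta}$, a definite fraction of $B_{\theta^2}(q)$ lies in $\{\rho>\theta^2/4\}$. Therefore
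$$\int_{B_{\theta^2}(q)}|A-M|^2\le C\theta^{2n}e(q,\theta^2r)+C\int_{B_{\theta^2}(q)\cap\{\rho>\theta^2/4\}}|A-M|^2 .$$
Each point of $B_\theta\cap\{\rho\le\theta^2/4\}$ belongs to $B_{\theta^2}(q)$ for a set of $q$ of measure comparable to $\theta^{2(n-1)}$. Integrate over $q$ and use (3.1). Since $e(p,\theta r)\le C(|A-M|^2)_{B_\theta}$, the lemma follows after renaming $\iota$. ∎

Fix $0\le\zeta\in\mathrm{Lip}_c(B_{r_0/2}(p_0))$ and put $\psi=\zeta^2$. Define
$$\mathcal E(r)=\frac1r\int\psi(p)\,c_{p,r}^2\,e(p,r)\,d\sigma(p).$$
Define $\mathcal K(r)$ and $\mathcal H(r)$ in the same way from $k$ and $h$, and put $\mathcal A=\mathcal E+\mathcal K+\mathcal H$. Then $\mathcal A(r)\le C'r^{-5/4}$. We have $\psi(x)\le2\psi(y)+C'r^2$ whenever $\mathsf d(x,y)\le r$. So moving the argument of $\psi$ by a distance $r$ in such integrals costs a factor $2$ and a term $o(1)$.

Let $M(x)$ be the mean of $\operatorname{diag}(A',|\nabla f|^2)$ with respect to the weight $(r/4-\mathsf d(x,\cdot))_+$. Write $M=\operatorname{diag}(B^{-1},c^2)$, with $B=(B^{ij})$. In the normalisation at $(p,r)$,
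$$|M-I|+r|\nabla M|\le C\sqrt{e(p,r)}\quad\text{on }B_{r/2}(p). \tag{3.3}$$

Put $t=f/(cr)$. Fix a smooth non-decreasing $\chi$ with $\chi=0$ on $(-\infty,\frac1{20}]$ and $\chi=1$ on $[\frac1{10},\infty)$. Near $\operatorname{supp}\zeta$, set $\chi_r=\chi(t)$ on $\{\rho<r/5\}$ and $\chi_r=1$ elsewhere. By Lemma 3.2, $\chi_r$ is Lipschitz and passes from $0$ to $1$ inside $\Pi=\{r/25<\rho<r/8\}$.

**Lemma 3.4.** *The flux $\mathcal F(r)=\int\psi\,\mathrm{Hess}f(\nabla f,\nabla\chi_r)$ satisfies, as $r\to0$,*
$$\mathcal F(r)\ge c_1\mathcal K(\theta r)-C\sqrt{\mathcal E(r)\mathcal A(r)}-o(1)\big(1+\mathcal A(r)\big).$$

*Proof.* All integrands below are supported in $\{\rho<r/5\}$. They are invariant under linear changes of $(u_i)$ and homogeneous of degree two in $f$. So we may estimate them on $B_{r/2}(p)$ in the normalisation at $(p,r)$, multiply by $r^{1-n}c_{p,r}^2$, and integrate in $p$. Put
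$$\xi=\sqrt{e(p,r)}+|A-I|1_\Pi,\qquad\xi'=\xi+r|\mathrm{Hess}\,u|+r|\mathrm{Hess}f|1_\Pi .$$
By Cauchy–Schwarz, an integrand bounded by $C(\psi r^{-2}\xi\xi'+|\nabla\psi|r^{-1}\xi'+\psi)$ contributes at most the error in the statement. We write $\simeq$ for equality up to such terms.

By (3.3), $\nabla t=\nabla f/(cr)+O(\xi/r)$ on $\Pi$. The tensor $c^{-2}\nabla f\otimes\nabla f+B^{ij}\nabla u_i\otimes\nabla u_j$ differs from the metric by $O(\xi)$ there, and $\operatorname{tr}\mathrm{Hess}f=f=O(r)$. Hence
$$\begin{aligned}\mathcal F(r)&\simeq\int\frac{\psi\chi'(t)}{cr}\mathrm{Hess}f(\nabla f,\nabla f)\simeq-\int\frac{\psi\chi'(t)c}{r}B^{ij}\,\mathrm{Hess}f(\nabla u_i,\nabla u_j)\\&=\int\frac{\psi\chi'(t)c}{r}B^{ij}\Big(\tfrac12\langle\nabla f,\nabla A_{ij}\rangle-\langle\nabla u_i,\nabla A_{jn}\rangle\Big).\end{aligned}$$

Since $u_i$ is harmonic, the term containing $A_{jn}$ equals
$$\frac1r\int A_{jn}\big\langle\nabla u_i,\nabla(\psi\chi'(t)cB^{ij})\big\rangle .$$
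This is $\simeq0$, because on $\Pi$ we have $A_{jn}=O(\xi)$, $\langle\nabla u_i,\nabla t\rangle=O(\xi/r)$ and $\nabla(cB)=O(\xi/r)$.

In the remaining term we integrate by parts over the whole layer, including $\Sigma$. Using (3.3) and $|\nabla A'|\le C|\mathrm{Hess}\,u|$, we get
$$\mathcal F(r)\simeq\frac12\int\psi c^2B^{ij}\langle\nabla\chi_r,\nabla A_{ij}\rangle\simeq\int(1-\chi_r)\,\psi c^2B^{ij}\,d\mu_{ij}.$$
Since $\mu\ge0$ and $\chi_r=0$ on $\{\rho<\theta r\}$, Fubini's theorem bounds the last integral from below by $c_1\mathcal K(\theta r)-o(1)$. ∎

*Proof of Proposition 3.1.* Testing (2.2) with $\psi\chi_r$ gives
$$\int\chi_r\Big[\psi\big(|\mathrm{Hess}f|^2+(K+1)z^2\big)+\mathrm{Hess}f(\nabla f,\nabla\psi)\Big]\le-\mathcal F(r). \tag{3.4}$$
In particular $\frac12\int\psi\chi_r|\mathrm{Hess}f|^2+\mathcal F(r)\le C'$. Fubini's theorem also gives
$$\mathcal H(r)\le C\int_{\{\rho<r\}}\psi\chi_{\theta^3r}|\mathrm{Hess}f|^2+o(1).$$

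Let a subscript $j$ denote the value at $r=\theta^j$. For $\kappa\in(0,1)$ put $\mathcal T_j=\mathcal E_j+\kappa^2(\mathcal K_j+\mathcal H_j)$. Then $\sqrt{\mathcal E_j\mathcal A_j}\le\mathcal T_j/\kappa$. So Lemma 3.4 yields, for large $j$,
$$\kappa^2(\mathcal K_j+\mathcal H_j)\le C'+C\kappa(\mathcal T_{j-1}+\mathcal T_{j+3}).$$
Integrating Lemma 3.3 gives
$$\mathcal E_j\le C\theta\,\mathcal E_{j-1}+C\theta^2\mathcal E_{j+1}+C\iota\theta^{-1}(\mathcal K_{j-1}+\mathcal H_{j-1})+o(1). \tag{3.5}$$

Choose $\theta$, $\kappa$ and $\iota$, in this order, so that
$$C\theta^{1/2}\le\tfrac18,\qquad C\kappa\le\tfrac18\min\{\theta^{9/2},c_1\},\qquad C\iota/\theta\le\kappa^2/8 .$$
This fixes $\epsilon$ and $\epsilon_0$ in terms of $n$. For large $j$ we obtain
$$\mathcal T_j\le C'+\tfrac14\mathcal T_{j-1}+\tfrac18\theta^{3/2}\mathcal T_{j+1}+\tfrac18\theta^{9/2}\mathcal T_{j+3}.$$
For $s>0$, the sequence $\mathcal T_j-s\theta^{-3j/2}$ satisfies the same inequality. It tends to $-\infty$, because $\mathcal T_j\le C'\theta^{-5j/4}$. Its maximum is therefore either attained at the initial index or bounded by $2C'$. Letting $s\to0$ shows that $\mathcal T_j$ is bounded.

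Consequently $\int\psi|\mathrm{Hess}f|^2<\infty$ and $\mathcal H_j\to0$. Put $\bar{\mathcal K}=\limsup\mathcal K_j$. Then (3.5) gives $\limsup\mathcal E_j\le\kappa^2\bar{\mathcal K}$, and Lemma 3.4 gives
$$\limsup_j\mathcal F_j\ge(c_1-2C\kappa)\bar{\mathcal K}\ge0 .$$

The functions $z_r=\chi_rz+(1-\chi_r)c$ converge to $z$ in $L^2$. By (3.3),
$$\int\psi|\nabla z_r|^2\le C\int\psi|\mathrm{Hess}f|^2+C\mathcal E(r)+o(1).$$
So $z\in W^{1,2}$ near $p_0$. Passing to the limit in (3.4) gives $\frac12\mathbf\Delta z^2\ge|\nabla z|^2+(K+1)z^2$ when tested with $\psi=\zeta^2$. This suffices for all Lipschitz $\psi\ge0$: if $\zeta_0$ is a cut-off equal to $1$ on $\operatorname{supp}\psi$ and $s>0$, then $\psi+s\zeta_0^2=(\zeta_0\sqrt{\psi+s})^2$.

Lemma 2.1 shows that $z$ is bounded near $p_0$, and (2.3) finishes the proof. ∎

### 3.2. Thick boundaries

**Proposition 3.5.** *Let $p\in\Sigma$, and suppose that $\bar B_{20R}(p)$ lies in a thick open set. Then $\mathbf\Delta\rho\le\sigma-K\rho\,\mathfrak m$ on $B_R(p)$. If moreover $|K|R^2\le\frac12$, then*
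$$\sigma(B_R(p))\ge\frac{\mathfrak m(B_{R/3}(p))}{2R}. \tag{3.6}$$

*Proof.* For large $\lambda$, let $f\in W_0^{1,2}(B_{20R}(p)\setminus\Sigma)$ solve
$$\Delta f=\lambda\big(f-(\rho-\lambda^{-2})_+\big).$$
Then $0\le f\le20R$ and $\int|\nabla f|^2\le C\lambda$. Also $f\to\rho$ in $L^2$ as $\lambda\to\infty$. Near $\Sigma$ we have $\Delta f=\lambda f$, so (2.4) applies. Put
$$z=|\nabla f|,\qquad w=\Big(z-\frac\lambda{K+\lambda}\Big)_+,\qquad F=\Sigma\cap\bar B_{15R}(p)\cap\{\Theta\le\tfrac12-\epsilon_0\}.$$
The set $F$ is compact. By (2.2), (2.3) and Proposition 3.1,
$$\mathbf\Delta w\ge(K+\lambda)w\quad\text{on }B_{15R}(p)\setminus F. \tag{3.7}$$

*Step 1. For fixed $\lambda$, $\liminf_{r\to0}r^{-2}\int_{B_{2r}(F)}z=0$.*

We use a weighted form of the covering argument of [CN13]. Put $P(x,r)=r^{n-3}\sup_{B_{4r}(x)}f$. Call $y$ *pinched at $r$* if $V(y,\iota r)-V(y,r/\iota)\le\iota$.

We claim that there are $\gamma,\iota,r_1\in(0,\frac1{10})$ with the following property. If $x\in F$, $r\le r_1$, and the points $y_i\in F\cap B_r(x)$ are $\gamma r$-separated and pinched at $r$, then
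$$\sum_iP(y_i,\gamma r)\le\tfrac12P(x,r). \tag{3.8}$$

Fix a small $\gamma$, and suppose that (3.8) fails along a sequence with $\iota\to0$ and $r/\iota\to0$. After rescaling, the points $y_i$ converge to vertices of a cone $Y$. Let $\mathbb R^k$ be its set of vertices. Then there are at most $C\gamma^{-k}$ points $y_i$.

If $k\le n-3$, then (2.4) bounds the sum by $C\gamma^{\beta_0}P(x,r)$.

Otherwise $Y$ is the product of $\mathbb R^{n-2}$ and a two-dimensional cone. It has non-empty boundary, by thickness and Theorem 2.2(2), and its vertex density is at most $\frac12-\epsilon_0$. One-dimensional cross-sections are circles or intervals [KL16]. So $Y$ is a Euclidean wedge of angle at most $\pi(1-2\epsilon_0)$. The functions $f/\sup_{B_{4r}(x)}f$ subconverge to a harmonic function that is bounded by $1$ and vanishes on $\partial Y$. Comparison in the wedge of angle $\pi(1-2\epsilon_0)$ bounds it by $C\gamma^{1+\epsilon_0}$ within distance $4\gamma$ of the limits of the $y_i$. Hence the sum is eventually at most $C\gamma^{\epsilon_0}P(x,r)$.

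In both cases $C$ is independent of $\gamma$. This proves (3.8) for small $\gamma$.

Let $s_j=\gamma^jr_1$. By monotonicity of $V$, each point of $F$ fails to be pinched at $s_j$ for at most $N_0$ indices $j$, with $N_0$ independent of the point. Given $J$, split $F$ into at most $(J+1)^{N_0}$ classes according to the exceptional indices $j<J$. Cover each class by balls of radius $s_0$, and refine the cover $J$ times using maximal separated subsets of the class. The sum of the values of $P$ grows by a bounded factor at an exceptional index, and it is halved at every other index.

So $F$ is covered by balls $B_{s_J}(x_i)$ with $\sum_iP(x_i,s_J)\le CJ^{N_0}2^{-J}$. Caccioppoli's inequality gives $\int_{B_{3r}(x)}z\le Cr^2P(x,r)$, and Step 1 follows.

*Step 2. The comparison off $\Sigma$.* Test (3.7) with $(1-\chi)\varphi$, where $\chi$ is a cut-off for $F$ at scale $r$ and $0\le\varphi\in\mathcal D(B_{15R}(p))$. By Step 1,
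$$\int w\Delta\varphi\ge(K+\lambda)\int w\varphi .$$
Using this with three nested cut-offs gives $\|w\|_{L^1(B_{10R}(p))}\le C\lambda^{-2}$, with $C$ independent of $\lambda$. By Lemma 2.1, $w\le C\lambda^{-2}$ on $B_{5R/2}(p)$.

Since $f=0$ on $\Sigma$, we get $f\le(\frac\lambda{K+\lambda}+C\lambda^{-2})\rho$ on $B_R(p)$. The equation for $f$ now yields $\Delta f\le-K\rho+C/\lambda$ on $B_R(p)\setminus\Sigma$. Letting $\lambda\to\infty$ gives $\mathbf\Delta\rho\le-K\rho\,\mathfrak m$ there.

*Step 3. The boundary term.* Test the last inequality with $\eta\tau_r$, where $\eta\ge0$ is Lipschitz and vanishes outside $B_R(p)$. Lemma 2.4 gives
$$-\int\langle\nabla\rho,\nabla\eta\rangle\le\int\eta\,d\sigma-K\int\rho\eta .$$
This is the first claim. For $\eta=(R-\mathsf d(p,\cdot)-2\rho)_+$ we have $-\langle\nabla\rho,\nabla\eta\rangle\ge1$ on $\{\eta>0\}$, and this set contains $B_{R/3}(p)$. This gives (3.6). ∎

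### 3.3. Proof of Theorem 1.3

By Proposition 3.5 it remains to show that $X$ is thick. Call a boundary point *bad* if it has no thick neighbourhood. The complement of the set of bad points is open and thick.

Suppose that bad points exist. Let $v>0$ be the supremum of their densities over all $K$ and all $\mathrm{ncRCD}(K,n)$ spaces. Put $c_0=v\omega_n/(4\cdot3^n)$, so that $c_0<\omega_{n-1}$.

Take bad points $p_j$ with $\Theta(p_j)\to v$. Arbitrarily close to $p_j$ there are boundary points $q_j$ and arbitrarily small $s$ with $\sigma(B_s(q_j))<c_0s^{n-1}$. By density we may take $q_j$ regular. Then the infimum $r_j$ of such radii $s$ is positive.

Rescale by $r_j$. If $q_j$ is close enough to $p_j$ and $r_j$ is small enough, a subsequence converges to an $\mathrm{ncRCD}(0,n)$ space $(Y,q)$ in which all volume ratios are at least $v$. By Theorem 2.2(2),
$$q\in\operatorname{supp}\sigma,\qquad\sigma(B_1(q))\le c_0 .$$

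A bad point $y\in Y$ has $v\le V(y,R)\le\Theta(y)\le v$ for all $R$, so it is a cone vertex. Hence $\sigma(B_R(y))=\alpha R^{n-1}$, where $\alpha=\lim_{R\to\infty}R^{1-n}\sigma(B_R(q))$. The number $\alpha$ is independent of $y$, and it is positive because $\sigma\ne0$.

Now let $p\in\partial Y$ and $R>0$. If $\bar B_{R/2}(p)$ contains a bad point, then $\sigma(B_R(p))\ge\alpha(R/2)^{n-1}$. If it does not, (3.6) applies with radius $R/40$. So $Y$ is thick. But then (3.6) gives $\sigma(B_1(q))\ge2c_0$, a contradiction. ∎

Testing with $\eta\tau_r$ as above also shows that
$$\mathbf\Delta\rho=\sigma+|K|\rho\,\mathfrak m-\nu, \tag{3.9}$$
where $\nu\ge0$ is a Radon measure with $\nu(\Sigma)=0$. Testing (3.9) with a Lipschitz cut-off gives $\nu(B_s(x))\le Cs^{n-1}$, locally uniformly.

By (2.7), $\nu$ disintegrates into the measures $\nu_\alpha=|K|s\,h_\alpha\,ds-Dh_\alpha$. They are non-negative for a.e. $\alpha$, because the endpoints of the rays form an $\mathfrak m$-null set and the jump of $h_\alpha$ is non-positive. Thus $e^{-|K|s^2/2}h_\alpha(s)$ is non-increasing. In particular $h_\alpha(0+)>0$, and for $t<s<r\le1$
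$$h_\alpha(s)\le Ch_\alpha(t),\qquad\nu_\alpha((t,r))\le(1+Cr^2)h_\alpha(t). \tag{3.10}$$

## 4. The Reilly inequality

### 4.1. Tangential gradients and potentials

Cover $\sigma$-almost all of $\Sigma$ by bi-Lipschitz images of subsets of $\mathbb R^{n-1}$. These charts are metrically differentiable almost everywhere [Kir94]. Since $\sigma$ is locally doubling and almost every point is regular, the resulting norms are Euclidean.

Hence a Lipschitz function $b$ on $\Sigma$ has a gradient $\nabla_\Sigma b$ almost everywhere. It is local, satisfies the Leibniz rule, and has norm $\operatorname{lip}b$. At almost every $p$, the blow-ups of $b$ are the linear function $\langle\nabla_\Sigma b(p),\cdot\rangle$. By locality, $\nabla_\Sigma$ extends to functions that are Lipschitz on each of countably many Borel sets covering almost all of $\Sigma$.

Write $\mathsf R=(1-\Delta)^{-1}$. Let $a$ be bounded with compact support, and let $\omega=a\sigma$ or $\omega=a\delta_r\mathfrak m$. Then $\mathsf R\omega\in W^{1,2}(X)$ by Lemma 2.3. We have $|\omega|(B_s(x))\le Cs^{n-1}\min\{1,s/\rho(x)\}$. The heat kernel bounds therefore show that $\mathsf R\omega$ is bounded and that, on bounded sets,
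$$|\nabla\mathsf R\omega|(x)\le C\int\mathsf d(x,y)^{1-n}d|\omega|(y)\le C(1+|\log\rho(x)|). \tag{4.1}$$
So $\nabla\mathsf R\omega$ is bounded in $L^p_{loc}$ for every $p<\infty$, and $\mathsf R\omega$ is locally Hölder continuous. These bounds are uniform in $r$ and along non-collapsed sequences.

### 4.2. Proof of Theorem 1.4

Extend $a$ to an element of $\mathrm{Lip}_c(X)$. As in Section 3.1, we may assume $\psi=\zeta^2$ with $0\le\zeta\in\mathrm{Lip}_c(X)$. Constants may depend on all the data except $r$.

*Step 1. Approximation.* Put $f_r=f+\mathsf R(a\delta_r\mathfrak m-a\sigma)$. Then $f_r\in D(\Delta)$ is locally Lipschitz, and
$$\Delta f_r=G_r-a\delta_r,\qquad G_r=G+f_r-f .$$
Let $\pi_r=(r-\rho)_+^2/(2r)$ and $v_r=f_r-f+a\pi_r$. We have $\mathbf\Delta\pi_r=\delta_r\mathfrak m-(1-\tau_r)\mathbf\Delta\rho$. So (3.9) gives
$$(1-\mathbf\Delta)v_r=a(1-\tau_r)(|K|\rho\,\mathfrak m-\nu)+\big(a\pi_r-\langle\nabla a,\nabla\pi_r\rangle\big)\mathfrak m-\operatorname{div}(\pi_r\nabla a).$$
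Let $\omega_r$ be the restriction of $\nu+\mathfrak m$ to $\operatorname{supp}a\cap\{\rho<r\}$. Test with $v_r$, and apply Lemma 2.3 to $\omega_r$ together with Hölder's inequality. This gives
$$\|v_r\|_{W^{1,2}}\le C\,\omega_r(X)^{\frac{n+1}{2n}}+Cr^{3/2}. \tag{4.2}$$
In particular $f_r\to f$ in $W^{1,2}$ and $G_r\to G$ in $L^2$.

*Step 2. Bochner's inequality.* Put $S=\mathrm{Hess}f_r+a\delta_r\,N\otimes N$. Then
$$|\mathrm{Hess}f_r|^2-(\Delta f_r)^2=|S|^2-G_r^2+2a\delta_r\big(\Delta f_r-\mathrm{Hess}f_r(N,N)\big).$$
For $\varphi\in\mathrm{Lip}_c(X\setminus\Sigma)$, integration by parts in $X$ and along the rays gives
$$\int\varphi\big(\Delta f_r-\mathrm{Hess}f_r(N,N)\big)=-\int\langle\nabla\varphi,\nabla f_r\rangle^T+\int_Q\int\varphi f_r'\,dDh_\alpha\,d\mathfrak q .$$
Here a prime is the derivative along the ray. Apply this to $\varphi=\psi a\,\phi(\rho)$. No derivative of $\phi$ occurs, so we may let $\phi(\rho)$ increase to $\delta_r$.

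Define
$$\mathcal R^r=\int\Big[\psi\big(|S|^2-G_r^2+K|\nabla f_r|^2\big)+S(\nabla f_r,\nabla\psi)-G_r\langle\nabla f_r,\nabla\psi\rangle\Big],$$
$$\mathcal B^r=\int\delta_r\langle\nabla f_r,2\psi\nabla a+a\nabla\psi\rangle^T .$$
Then (2.1) for $f_r$ becomes
$$\mathcal R^r\le\mathcal B^r+2\int_Q\int\psi a\delta_rf_r'\,d\nu_\alpha\,d\mathfrak q+o(1). \tag{4.3}$$
The term $o(1)$ comes from replacing $-Dh_\alpha$ by $\nu_\alpha$. It is bounded by $C\int_{\{\rho<r\}}\psi|\nabla f_r|$.

*Step 3. A Hardy inequality on the rays.* By (2.8) and $h_\alpha(0+)>0$, the function $f_r'$ is absolutely continuous up to $s=0$ on almost every ray. Lemma 2.4 and Fatou's lemma show that $f_r'(0)=0$.

On $\{\rho<r\}$ put $q=Nf_r+a\tau_r$ and $w=\zeta q$. Then $w(0)=0$ and
$$w'=\zeta S(N,N)+\zeta\tau_rNa+qN\zeta .$$
The last two terms tend to zero in $L^2(\{\rho<r\})$. Since $w(s)^2\le s\int_0^sw'^2$, Fubini's theorem and (3.10) give
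$$\int_{(0,r)}\frac{w^2}s\,d\nu_\alpha\le(1+Cr^2)\int_0^rw'^2h_\alpha\,ds,\qquad\frac1{r^2}\int_0^rw^2h_\alpha\,ds\le C\int_0^rw'^2h_\alpha\,ds. \tag{4.4}$$

We have $\delta_r/\tau_r=1/s$ for $s<r$, and
$$2af_r'=2a(q-a\tau_r)\le\frac{2q^2}{3\tau_r}-\frac12a^2\tau_r .$$
So (4.3) and the first inequality of (4.4) imply, for small $r$,
$$\mathcal R^r-\frac34\int_{\{\rho<r\}}\psi|S|^2+\frac12\int\psi a^2\delta_r\tau_r\,d\nu\le\mathcal B^r+o(1). \tag{4.5}$$

*Step 4. Uniform bounds.* Let $y_r=\big(1+|\nabla f_r|^2+a^2(1-\tau_r^2)\big)^{1/2}$. Then
$$y_r\nabla y_r=S(\nabla f_r,\cdot)-a\delta_rq\,N+a(1-\tau_r^2)\nabla a .$$
The second inequality of (4.4) gives $\|\zeta y_r\|_{W^{1,2}}\le C(1+\|\zeta S\|_2)$. Lemma 2.3, applied to $\delta_r\mathfrak m$, gives
$$|\mathcal B^r|\le C\int\zeta y_r\delta_r\le C(1+\|\zeta S\|_2).$$
So (4.5) bounds $\|\zeta S\|_2$, $\|\zeta y_r\|_{W^{1,2}}$ and $\int\psi a^2\delta_r\tau_r\,d\nu$ independently of $r$.

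Away from $\Sigma$ we have $S\to\mathrm{Hess}f$ in $L^2_{loc}$. Hence $|\mathrm{Hess}f|\in L^2_{loc}(X)$, and $S\rightharpoonup\mathrm{Hess}f$ on bounded sets.

Let $z=|\nabla f|$. Then $(1+z^2)^{1/2}\in W^{1,2}_{loc}(X)$, and by locality its gradient is bounded by $|\mathrm{Hess}f|$. Applying this to $tf$, dividing by $t$ and letting $t\to\infty$ shows that $z\in W^{1,2}_{loc}(X)$.

Next apply the bound on the $\nu$-integral to $\mathsf R(\tilde a\sigma)$, where $\tilde a=\zeta=1$ on a given ball $B$. It gives $\nu(B\cap\{r/2\le\rho<r\})\le Cr$. Summing over dyadic scales, we get $\omega_r(X)\le Cr$. Now (4.2) improves to $\|\nabla v_r\|_2^2=o(r)$. The tangential part of $\nabla(a\pi_r)$ is $O(r)$. Therefore
$$\int\delta_r\langle\nabla(f_r-f),\nabla(f_r-f)\rangle^T\to0. \tag{4.6}$$

*Step 5. Boundary values.* By Lemma 2.3, $z^*\in L^2_{loc}(\sigma)$. The Poincaré inequality gives, for nearby $p,p'\in\Sigma$ and small $s$,
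$$|f(p)-(f)_{B_s(p)}|\le Cs\,z^*(p),\qquad|f(p)-f(p')|\le C\mathsf d(p,p')\big(z^*(p)+z^*(p')\big). \tag{4.7}$$
So $f$ is locally $Ck$-Lipschitz on $\{z^*\le k\}$, and $\nabla_\Sigma f$ is defined. As in [Haj96], bounded $Ck$-Lipschitz extensions from these sets converge to $f$ in $L^2_{loc}(\sigma)$ together with their tangential gradients. This is because $k^2\sigma(\{z^*>k\})\to0$ locally.

Let $b\in\mathrm{Lip}(X)$. Almost every $p\in\Sigma$ is a regular point, a Lebesgue point of $z$, and a density point of some set $\{z^*\le k\}$ along which $f$ and $b$ are differentiable at $p$. Blow up at such a point.

The functions $(f-f(p))/r$ subconverge, strongly away from the boundary, to a harmonic function $\ell$ with $|\nabla\ell|\equiv z(p)$. So $\ell$ is affine, and the convergence is strong in $W^{1,2}_{loc}$ up to the boundary. Passing to the limit in the equation gives $\partial_n\ell=-a(p)$, and (4.7) gives $\nabla'\ell=\nabla_\Sigma f(p)$. This proves the formula for the trace of $z$.

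A blow-up of $b$ satisfies $b_\infty(x)=\langle\nabla_\Sigma b(p),x'\rangle+O(x_n)$. Integrate by parts in $x'$ in (2.6). It follows that every limit point of $[\langle\nabla f,\nabla b\rangle^T]_r(p)$ lies within $Cz(p)/\Lambda$ of $\langle\nabla_\Sigma f,\nabla_\Sigma b\rangle(p)$. These averages are dominated by $C_\Lambda z^*$. Letting $r\to0$ and then $\Lambda\to\infty$ in (2.5), we obtain
$$\int\varphi\,\delta_r\langle\nabla f,\nabla b\rangle^T\to\int\varphi\langle\nabla_\Sigma f,\nabla_\Sigma b\rangle\,d\sigma\qquad\text{for all }\varphi\in C_c(X). \tag{4.8}$$

By (4.6) and (4.8), $\mathcal B^r$ converges to the right side of (1.1). The lower limit of the left side of (4.5) is at least $\mathcal R_\psi(f)$. This proves the theorem. ∎

**Corollary 4.1.** *In the situation of Theorem 1.4, let $0\le\psi\in\mathcal D(X)$. Then*
$$\int\Big[\psi G^2+2G\langle\nabla f,\nabla\psi\rangle+\mathrm{Hess}\,\psi(\nabla f,\nabla f)\Big]\ge K\int\psi|\nabla f|^2-2\int\psi\langle\nabla_\Sigma f,\nabla_\Sigma a\rangle\,d\sigma .$$

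*Proof.* Test the equation for $f_r$ with $\langle\nabla f_r,\nabla\psi\rangle$. This gives
$$\int\Big[G_r\langle\nabla f_r,\nabla\psi\rangle+S(\nabla f_r,\nabla\psi)+\mathrm{Hess}\,\psi(\nabla f_r,\nabla f_r)\Big]=\int a\delta_r\big(\langle\nabla f_r,\nabla\psi\rangle^T+2Nf_r\,N\psi\big).$$
By (4.1), $\nabla f_r\to\nabla f$ in $L^4_{loc}$, so the left side converges. The term with $N\psi$ tends to zero: $\int\delta_r|N\psi|^2\to0$ by Lemma 2.4, and $\int\delta_ry_r^2$ is locally bounded by Step 4. So the right side converges to $\int a\langle\nabla_\Sigma f,\nabla_\Sigma\psi\rangle\,d\sigma$. Insert the resulting identity in (1.1) and drop the term $\psi|\mathrm{Hess}f|^2$. ∎

## 5. Quasiconvexity of the boundary

### 5.1. A Sobolev inequality on the boundary

For $\epsilon>0$, let $\mathsf d^\epsilon(x,y)$ be the infimum of $\sum\mathsf d(x_i,x_{i+1})$ over chains in $\Sigma$ from $x$ to $y$ with steps shorter than $\epsilon$. Since $\Sigma$ is proper, $\mathsf d^\epsilon\uparrow\mathsf d_{\partial X}$ as $\epsilon\downarrow0$. Truncations of $\mathsf d^\epsilon(x,\cdot)$ are Lipschitz and have slope at most $1$.

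**Lemma 5.1.** *Let $|K|\le1$, $x\in\Sigma$ and $\mathfrak m(B_1(x))\ge v$. With constants depending only on $n$, $v$ and $\iota$, every $b\in\mathrm{Lip}_c(\Sigma\cap B_3(x))$ satisfies*
$$\|b\|_{L^2(\sigma)}\le\iota\|\nabla_\Sigma b\|_{L^2(\sigma)}+C_\iota\|\mathsf R(b\sigma)\|_{W^{1,2}}\qquad\text{for all }\iota>0. \tag{5.1}$$
*Moreover $\sigma(\{\mathsf d^\epsilon(x,\cdot)<1\})\ge c(n,v)>0$ for every $\epsilon>0$.*

*Proof.* Let $f=\mathsf R(b\sigma)$ and $z=|\nabla f|$. Let $\zeta$ be a cut-off equal to $1$ on $B_3(x)$ and supported in $B_4(x)$. By (1.1),
$$\|\zeta\,\mathrm{Hess}f\|_2^2\le C\|f\|_{W^{1,2}}^2+C\|\zeta z\|_{L^2(\sigma)}\|\nabla_\Sigma b\|_{L^2(\sigma)}.$$
Together with Lemma 2.3, this gives
$$\|\zeta z\|_{W^{1,2}}\le C\big(\|f\|_{W^{1,2}}+\|\nabla_\Sigma b\|_{L^2(\sigma)}\big).$$
We have $|b|\le\zeta z$ on $\Sigma$, so Lemma 2.3 yields (5.1). Since $\|f\|_{W^{1,2}}\le C\|b\|_{L^2(\sigma)}$, it also yields
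$$\|b\|_{L^{p_*}(\sigma)}\le C\big(\|\nabla_\Sigma b\|_{L^2(\sigma)}+\|b\|_{L^2(\sigma)}\big).$$

For the last claim we use the iteration of [Car96]. Let $W(s)=\sigma(\{\mathsf d^\epsilon(x,\cdot)<s\})$. Taking $b=(s-\mathsf d^\epsilon(x,\cdot))_+$ gives $W(s)\ge cs^2W(s/2)^{2/p_*}$ for $s\le1$. Hence
$$W(1)\ge c'\,W(2^{-k})^{(2/p_*)^k}\quad\text{for all }k .$$
For $s<\epsilon$ we have $W(s)=\sigma(B_s(x))$. So the last factor tends to $1$ by Theorem 1.3. ∎

### 5.2. A Liouville property on cones

The next lemma is a Gaussian version of the argument of Choi and Wang [CW83].

**Lemma 5.2.** *Let $\mathrm{ncRCD}(K_j,n)$ spaces $X_j$, with $K_j\to0$, converge without collapse to a cone $Y$ with vertex $o$ and non-empty boundary. Let $a_j:\partial X_j\to[0,1]$ be Lipschitz with $\|\nabla_\Sigma a_j\|_\infty\to0$. If $a_j\sigma_j\rightharpoonup a\sigma$, then $a$ is constant.*

*Proof.* Let $\beta=\mathsf d(o,\cdot)^2/2$. Then $\Delta\beta=n$, $|\nabla\beta|^2=2\beta$, and $\beta$ is $1$-convex. So $(Y,e^{-\beta}\mathfrak m)$ is $\mathrm{RCD}(1,\infty)$ and satisfies a global Poincaré inequality.

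Let $\bar a$ be the mean of $a$ with respect to $e^{-\beta}\sigma$. Summing Lemma 2.3 over unit balls shows that $\varphi\mapsto\int(a-\bar a)\varphi e^{-\beta}d\sigma$ is bounded on the weighted Sobolev space. Hence there is $f$ in that space with
$$\int\langle\nabla f,\nabla\varphi\rangle e^{-\beta}=\int(a-\bar a)\varphi e^{-\beta}\,d\sigma\quad\text{for all }\varphi .$$
Equivalently, $\mathbf\Delta f=G\mathfrak m-(a-\bar a)\sigma$ with $G=\langle\nabla\beta,\nabla f\rangle$.

Let $\Psi\ge0$ be smooth and vanish for large arguments. We claim that
$$\int\Big[\Psi(\beta)G^2+2\Psi'(\beta)G\langle\nabla\beta,\nabla f\rangle+\Psi'(\beta)|\nabla f|^2+\Psi''(\beta)\langle\nabla\beta,\nabla f\rangle^2\Big]\ge0. \tag{5.2}$$

Take $\phi\in\mathcal D(Y)$ equal to $1$ near $\operatorname{supp}\Psi(\beta)$. Then $\phi f=\mathsf R(g\mathfrak m+\phi(a-\bar a)\sigma)$ for some $g\in L^2$. It suffices to prove (5.2) for every function $f$ of this form, with $G=f-g$. By continuity we may assume $g\in C_c(Y)$.

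Choose uniform approximations $g_j$ of $g$, and uniformly Lipschitz approximations $\phi_j$ of $\phi$ that equal $1$ near $\operatorname{supp}\Psi(\beta)$. Put
$$f_j=\mathsf R\big(g_j\mathfrak m+\phi_j(a_j-\bar a)\sigma_j\big).$$
By (4.1) and Section 2.2, $f_j\to f$ strongly in $W^{1,2}_{loc}$, and $\nabla f_j$ is bounded in $L^4_{loc}$. As in Lemma 5.1, $\nabla_\Sigma f_j$ is bounded in $L^2_{loc}(\sigma_j)$.

On a large ball choose $\beta_j\to\beta$ with $\Delta\beta_j=n$. To construct them, solve the Poisson equation with zero boundary values and correct the limit by harmonic approximation. By (2.2),
$$\tfrac12\mathbf\Delta\big(|\nabla\beta_j|^2-2\beta_j\big)\ge|\mathrm{Hess}\,\beta_j-\mathrm{Id}|^2+K_j|\nabla\beta_j|^2 .$$
Since $|\nabla\beta_j|^2-2\beta_j\to0$ in $L^1_{loc}$, we get $|\mathrm{Hess}\,\beta_j-\mathrm{Id}|\to0$ in $L^2_{loc}$. Now apply Corollary 4.1 to $f_j$ and $\psi=\Psi(\beta_j)$, and let $j\to\infty$. This proves (5.2).

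Return to the original $f$. Take $\Psi(t)=\chi(t/R)e^{-t}$, where $\chi$ is a non-increasing cut-off. Then $\Psi'\le-\Psi$ and $\Psi+2\Psi'+\Psi''=R^{-2}\chi''(t/R)e^{-t}$. Since $G=\langle\nabla\beta,\nabla f\rangle$ and $G^2\le2\beta|\nabla f|^2$, inequality (5.2) gives
$$\int\Psi(\beta)|\nabla f|^2\le\frac CR\int|\nabla f|^2e^{-\beta}.$$
Letting $R\to\infty$ gives $\nabla f=0$. Hence $a=\bar a$. ∎

*Proof of Theorem 1.5.* Suppose there are $x_j,y_j\in F$ with $\mathsf d(x_j,y_j)\to0$ and $\mathsf d_{\partial X}(x_j,y_j)/\mathsf d(x_j,y_j)\to\infty$. By monotonicity of $V$ and the pigeonhole principle, we can choose scales
$$\mathsf d(x_j,y_j)\ll r_j\ll\min\{1,\mathsf d_{\partial X}(x_j,y_j)\}$$
such that $(X,\mathsf d/r_j,x_j)$ subconverges to a cone based at its vertex. We work in these rescaled spaces.

Choose $\epsilon_j>0$ and $L_j\to\infty$ with $\mathsf d^{\epsilon_j}(x_j,y_j)\ge L_j$, and put
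$$a_j=\min\{\mathsf d^{\epsilon_j}(x_j,\cdot)/L_j,\,1\}.$$
Then $|\nabla_\Sigma a_j|\le1/L_j$. By Lemma 5.1 at $x_j$ and at $y_j$, each of the sets $\{a_j\le1/L_j\}$ and $\{a_j\ge1-1/L_j\}$ has $\sigma_j$-measure at least $c$ in $B_2(x_j)$.

By Lemma 5.2, a subsequence of $a_j$ converges weakly to a constant $\bar a$. Let $b_j=\phi_j(a_j-\bar a)$, where $\phi_j$ is a $2$-Lipschitz cut-off equal to $1$ on $B_2(x_j)$ and supported in $B_3(x_j)$. The functions $\mathsf R(b_j\sigma_j)$ are uniformly bounded and equicontinuous. Hence
$$\|\mathsf R(b_j\sigma_j)\|_{W^{1,2}}^2=\int\mathsf R(b_j\sigma_j)\,b_j\,d\sigma_j\to0 .$$
Since $\|\nabla_\Sigma b_j\|_{L^2(\sigma_j)}$ is bounded, (5.1) gives $\|b_j\|_{L^2(\sigma_j)}\to0$. This contradicts the two measure bounds. ∎

## 6. Gluing

### 6.1. First order structure of the glued space

Assume the hypotheses of Theorem 1.1. By Theorem 1.5, the boundaries are locally connected, so $\Sigma_i$ is open and closed in $\partial X_i$. By the same theorem, $\mathcal I$ is a locally bi-Lipschitz homeomorphism for the ambient distances $\mathsf d_0$ and $\mathsf d_1$.

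**Lemma 6.1.** *The map $\mathcal I$ preserves the boundary measures, and $|\nabla_\Sigma(b\circ\mathcal I)|=|\nabla_\Sigma b|\circ\mathcal I$ a.e. for every Lipschitz function $b$ on $\Sigma_1$.*

*Proof.* First let $b$ be bounded and $1$-Lipschitz. Then $u=b\circ\mathcal I$ is $1$-Lipschitz for $\mathsf d_{\partial X_0}$. By properness, the functions
$$u_\epsilon(x)=\inf_{y\in\Sigma_0}\big(u(y)+\mathsf d^\epsilon(x,y)\big)$$
increase to $u$ as $\epsilon\downarrow0$. They have slope at most $1$, and by Theorem 1.5 they are locally uniformly Lipschitz. So their differentials converge weakly* in every chart. Hence $|\nabla_\Sigma u|\le1$.

For general $b$ and $t>0$, the set $\{\operatorname{lip}b<t\}$ is a countable union of Borel sets on which $b$ is $t$-Lipschitz. Extending $b$ from these sets and using locality gives $|\nabla_\Sigma(b\circ\mathcal I)|\le|\nabla_\Sigma b|\circ\mathcal I$. Equality follows by symmetry. So the differential of $\mathcal I$ is almost everywhere an isometry, and the area formula [Kir94] shows that $\mathcal I$ preserves $\mathcal H^{n-1}$. ∎

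From now on we identify $\Sigma_0=\Sigma_1=\Sigma$. The symbols $\sigma$ and $\nabla_\Sigma$ have the same meaning on both sides.

Consider a sufficiently short chain in $Z$ that starts near a point of $\Sigma$. By induction on its steps, its junction points stay in a neighbourhood where $\mathcal I$ is $L$-bi-Lipschitz. Each excursion into one side can then be replaced by a step in the other side that is at most $L$ times longer.

So the inclusions $X_i\to Z$ are locally bi-Lipschitz, and they are local isometries off $\Sigma$. Thus $Z$ is a locally compact length space, and $\mathcal H^n_Z$ is the sum of the two measures. We denote it by $\mathfrak m$. Since $Z$ is complete, it is proper.

If $\Sigma$ is compact, bounded subsets of $Z$ lie within bounded distance of $\Sigma$ on each side, so $Z$ is complete. A double is complete because the folding map is $1$-Lipschitz. This justifies the last sentence of Theorem 1.1.

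**Lemma 6.2.** *$W^{1,2}(Z)$ is the space of pairs $(f_0,f_1)\in W^{1,2}(X_0)\times W^{1,2}(X_1)$ with equal traces on $\Sigma$, and gradients are computed on each side. Moreover $Z$ is infinitesimally Hilbertian and has the Sobolev-to-Lipschitz property. It is locally doubling and satisfies a local Poincaré inequality.*

*Proof.* The pairs with equal traces form a closed subspace containing $\mathrm{Lip}_c(Z)$. For Lipschitz functions, the slope in $Z$ equals $|\nabla f_i|$ a.e. on $X_i$. So for the first claim it suffices to approximate a compactly supported pair $f$ by Lipschitz functions.

Let $c_{p,r}$ now denote the $\sigma$-mean of the common trace over $B_r(p)\subset Z$, for $p\in\Sigma$. The Poincaré inequality on each side, Lemma 2.3 and Theorem 1.3 give, locally uniformly,
$$\int_{B_{3r}(p)}|f-c_{p,r}|^2\le Cr^2\int_{B_{Cr}(p)}|\nabla f|^2. \tag{6.1}$$
Take a maximal $r$-separated set $\{p_k\}\subset\Sigma$. Take $C/r$-Lipschitz functions $\phi_k\in[0,1]$, supported in $B_{3r}(p_k)$, whose sum is $1$ near $\Sigma$. By (6.1) and bounded overlap, the functions
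$$f+\sum_k\phi_k(c_{p_k,r}-f)$$
converge to $f$ in the Sobolev norm as $r\to0$. They are Lipschitz near $\Sigma$, and elsewhere they can be approximated on each side. This proves the first claim, and hence Hilbertianity.

Local doubling is clear, and (6.1) gives the Poincaré inequality. Finally, if $|\nabla f|\le1$, each $f_i$ has a $1$-Lipschitz representative. The two representatives agree on $\operatorname{supp}\sigma=\Sigma$, so they define a $1$-Lipschitz function on $Z$. ∎

### 6.2. Bochner's inequality

Let $\mathcal R_\psi$ now denote the sum of the functionals of the two sides.

**Proposition 6.3.** *Let $f\in D(\Delta_Z)$. Then $|\mathrm{Hess}f|\in L^2(Z)$, $|\nabla f|\in W^{1,2}(Z)$, and $\mathcal R_\psi(f)\le0$ for all $0\le\psi\in\mathrm{Lip}_c(Z)$.*

*Proof.* Suppose first that $g=f-\Delta f\in\mathrm{Lip}_c(Z)$, and let $\psi=\zeta^2$ with $0\le\zeta\in\mathrm{Lip}_c(Z)$. The normal derivative of $f$ need not be Lipschitz, so we use a Galerkin approximation. For $a\in\mathrm{Lip}_c(\Sigma)$ put
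$$f^a=\big(\mathsf R_0(g\mathfrak m+a\sigma),\ \mathsf R_1(g\mathfrak m-a\sigma)\big),\qquad J^a=(f^a_0-f^a_1)|_\Sigma .$$
Let $\|\cdot\|$ be the norm of $W^{1,2}(X_0)\times W^{1,2}(X_1)$. Then $\int J^aa\,d\sigma=\|f^a\|^2-\int gf^a$.

For a large constant $L$, and for pairs $v$ with $\Delta v=v-g$ off the boundaries, define
$$\mathcal Q(v)=\mathcal R_\psi(v)+L\Big(\|v\|^2-\int gv\Big),$$
$$\mathcal B(J,b)=\int\big[\langle\nabla_\Sigma J,2\psi\nabla_\Sigma b+b\nabla_\Sigma\psi\rangle+LJb\big]d\sigma .$$
Add the inequalities (1.1) for the two sides and use Lemma 6.1. This gives
$$\mathcal Q(f^a)\le\mathcal B(J^a,a). \tag{6.2}$$

The functional $\mathcal Q$ is a continuous quadratic polynomial in $(v,\zeta\,\mathrm{Hess}\,v)$. For large $L$, its quadratic part is at least $\frac12\|\zeta\,\mathrm{Hess}\,v\|_2^2+\|v\|^2$. So $\mathcal Q$ is convex, coercive and weakly lower semicontinuous. We also require $L>\|\nabla_\Sigma\zeta\|_\infty^2$.

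Applying (6.2) with $g=0$ shows that the linear part of $a\mapsto\mathcal B(J^a,\cdot)$ is positive definite. So every finite-dimensional subspace $E\subset\mathrm{Lip}_c(\Sigma)$ contains an element $a_E$ with
$$\mathcal B(J^{a_E},b)=0\quad\text{for all }b\in E .$$
By (6.2), $\mathcal Q(f^{a_E})\le0$. Hence $f^{a_E}$ and $\zeta\,\mathrm{Hess}f^{a_E}$ are bounded independently of $E$. By Theorem 1.4 and Lemma 2.3, so is $\zeta\nabla_\Sigma J^{a_E}$ in $L^2(\sigma)$.

Order the subspaces $E$ by inclusion, and pass to a subnet along which all three quantities converge weakly. Let $\hat f$ be the limit of $f^{a_E}$, let $\hat J$ be its jump on $\Sigma$, and let $Y$ be the limit of $\zeta\nabla_\Sigma J^{a_E}$. Then
$$\int\big[2\langle Y,\zeta\nabla_\Sigma b+b\nabla_\Sigma\zeta\rangle+L\hat Jb\big]d\sigma=0\quad\text{for all }b\in\mathrm{Lip}_c(\Sigma).$$

By the approximation in Step 5 of Section 4.2, we may take $b=\eta J^{a_E}$, where $\eta$ is any Lipschitz cut-off equal to $1$ on $\operatorname{supp}\zeta$. Passing to the limit once more gives
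$$\int\big[2|Y|^2+2\hat J\langle Y,\nabla_\Sigma\zeta\rangle+L\eta\hat J^2\big]d\sigma=0 .$$
Thus $Y=0$ and $\hat J=0$. By Lemma 6.2, $\hat f\in W^{1,2}(Z)$.

The boundary terms in the equations for $f^a$ cancel against test functions in $W^{1,2}(Z)$. So $\hat f-\Delta_Z\hat f=g$, and therefore $\hat f=f$. Since $\|f\|^2=\int gf$, lower semicontinuity gives
$$\mathcal R_\psi(f)=\mathcal Q(f)\le0 .$$

The map $a\mapsto f^a$ is affine. So Mazur's lemma provides a sequence $a_k$ along which
$$f^{a_k}\to f,\qquad\zeta\,\mathrm{Hess}f^{a_k}\to\zeta\,\mathrm{Hess}f,\qquad\zeta\nabla_\Sigma J^{a_k}\to0$$
strongly. Then $\zeta|\nabla f_i^{a_k}|\rightharpoonup\zeta|\nabla f_i|$ in $W^{1,2}(X_i)$. By the trace formula in Theorem 1.4, the traces of $|\nabla f_0^{a_k}|$ and $|\nabla f_1^{a_k}|$ differ by at most $|\nabla_\Sigma J^{a_k}|$. Hence the two traces of $\zeta|\nabla f|$ agree, and $\zeta|\nabla f|\in W^{1,2}(Z)$.

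Since $Z$ is proper, we can let $\zeta\uparrow1$ through $1$-Lipschitz cut-offs. The inequality $\mathcal R_{\zeta^2}(f)\le0$ then gives $\|\mathrm{Hess}f\|_2\le C(K)\|g\|_2$, and $|\nabla f|\in W^{1,2}(Z)$ with a bound of the same form. The general case follows from the density of $\mathrm{Lip}_c(Z)$ in $L^2$. ∎

### 6.3. Proof of Theorem 1.1

We use the following characterisation [AGS15, EKS15, AMS19]. An infinitesimally Hilbertian space with the Sobolev-to-Lipschitz property is $\mathrm{RCD}^*(K,n)$ if it satisfies two conditions. The first is $\int e^{-C\mathsf d(o,\cdot)^2}<\infty$ for some $o$ and $C$. The second is
$$\frac12\int|\nabla f|^2\Delta\varphi\ge\int\varphi\Big(\frac{(\Delta f)^2}n+\langle\nabla f,\nabla\Delta f\rangle+K|\nabla f|^2\Big) \tag{6.3}$$
for all $f\in D(\Delta)$ with $\Delta f\in W^{1,2}$, and all bounded $0\le\varphi\in D(\Delta)$ with bounded Laplacian. Moreover $\mathrm{RCD}^*(K,n)$ is equivalent to $\mathrm{RCD}(K,n)$ [CM21, Li24]. By Lemma 6.2, it remains to check these two conditions on $Z$.

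*Step 1. Sobolev test functions.* Let $f$ be as in (6.3), and put
$$z=|\nabla f|,\qquad\Gamma=|\mathrm{Hess}f|^2+\langle\nabla f,\nabla\Delta f\rangle+Kz^2\in L^1 .$$
After an integration by parts, Proposition 6.3 reads
$$\int\big[\psi\,\Gamma+z\langle\nabla z,\nabla\psi\rangle\big]\le0\qquad\text{for }0\le\psi\in\mathrm{Lip}_c(Z). \tag{6.4}$$
We extend this to bounded $0\le\psi\in W^{1,2}(Z)$ that vanish on $\{z>M\}$ for some $M$. (Compare [RZ94] for such weighted approximations in $\mathbb R^n$.) After a cut-off we may assume that $\psi$ has compact support.

Let $\psi_\epsilon=\sum_k\phi_k(\psi)_{B_k}$, where $\{\phi_k\}$ is a Lipschitz partition of unity subordinate to balls $B_k$ of radius $\epsilon$ with bounded overlap. Fix such a ball $B$, let $B'$ be a large fixed dilate of it, and put $\bar z=(z)_{B'}$. For every constant $c$,
$$\sup_B|\nabla\psi_\epsilon|\le C\epsilon^{-1}(|\psi-c|)_{B'} .$$
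If $\bar z\le2M$, take $c=(\psi)_{B'}$. If $\bar z>2M$, take $c=0$ and use $\bar z\psi\le2\|\psi\|_\infty|z-\bar z|$. In both cases the Poincaré inequality bounds $\int_B\bar z^2|\nabla\psi_\epsilon|^2$ by a constant times the integral of $|\nabla\psi|^2+|\nabla z|^2$ over a dilate of $B'$. The same bound holds for $\int_B|z-\bar z|^2|\nabla\psi_\epsilon|^2$, because $|\nabla\psi_\epsilon|\le C/\epsilon$.

So $(1+z)\nabla\psi_\epsilon$ is bounded in $L^2$, and it converges weakly to $(1+z)\nabla\psi$. Also $\psi_\epsilon\to\psi$ boundedly almost everywhere. Hence (6.4) holds for $\psi$.

*Step 2. The Bakry–Émery inequality.* Let $\chi$ be a smooth cut-off with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Take $\psi=\varphi\,\chi(z/M)$ in (6.4). The term containing $\chi'$ is bounded by $C\int_{\{z>M\}}|\nabla z|^2$, which tends to zero as $M\to\infty$. Moreover
$$\int z\chi(z/M)\langle\nabla z,\nabla\varphi\rangle=-\int\Big(\int_0^zt\chi(t/M)\,dt\Big)\Delta\varphi\ \longrightarrow\ -\frac12\int z^2\Delta\varphi .$$
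Since $|\mathrm{Hess}f|^2\ge(\Delta f)^2/n$, we obtain (6.3).

*Step 3. Volume growth.* For bounded $0\le\varphi\in W^{1,2}(Z)$, take $\psi=\varphi\,\chi(z/M)/(z+\iota)$ in (6.4). Let $M\to\infty$ and then $\iota\to0$. This gives
$$\int\Big[\langle\nabla z,\nabla\varphi\rangle+\varphi\big(Kz+1_{\{z>0\}}z^{-1}\langle\nabla f,\nabla\Delta f\rangle\big)\Big]\le0 .$$
Applied along the heat flow, it says that $|\nabla P_tf|$ is a weak subsolution of $\partial_t=\Delta-K$. Hence $|\nabla P_tf|\le e^{-Kt}P_t|\nabla f|$ for all $f\in W^{1,2}(Z)$.

We now use the standard proof of the reverse logarithmic Sobolev inequality [BGL14, Section 5.5]. It does not require conservation of mass. Take $0\ne f\in\mathrm{Lip}_c(Z)$ with $0\le f\le\frac14$, and let $v=P_1f$. For small $\iota>0$ put $\Psi(t)=(t+\iota)\log(t+\iota)-\iota\log\iota$. By Cauchy–Schwarz and the gradient estimate,
$$P_1\Psi(f)-\Psi(v)=\int_0^1P_s\Big(\frac{|\nabla P_{1-s}f|^2}{P_{1-s}f+\iota}\Big)ds\ge c(K)\frac{|\nabla v|^2}{v+\iota}.$$
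Since $\Psi(f)\le0$, the left side is at most $-(v+\iota)\log(v+\iota)$.

By the Sobolev-to-Lipschitz property, $\sqrt{-\log(v+\iota)}$ is therefore Lipschitz, uniformly in $\iota$. Choose $o$ with $v(o)>0$ and let $\iota\to0$. We get $v\ge c\,e^{-C\mathsf d(o,\cdot)^2}$. Since $\int v\le\int f<\infty$, the growth condition holds. This completes the proof. ∎

*Proof of Corollary 1.6.* Let $\Sigma_-$ be a compact component of $\partial X$, let $\Sigma_+=\partial X\setminus\Sigma_-$, and let $D=\mathsf d(\Sigma_-,\Sigma_+)>0$. Glue copies $X^k$ of $X$, $k\in\mathbb Z$, in a row, alternately along $\Sigma_+$ and $\Sigma_-$. The resulting space $\tilde X$ is a pointed limit of iterated doubles, so it is $\mathrm{RCD}(0,n)$ by Theorem 1.1. Each $X^k$ embeds isometrically, because folding is $1$-Lipschitz.

On $X^k$ define $b=kD+\min\{\mathsf d(\cdot,X^{k-1}),D\}$. This is a $1$-Lipschitz function on $\tilde X$. Repeated reflection of a shortest segment from $\Sigma_-$ to $\Sigma_+$ gives a unit speed curve $\gamma:\mathbb R\to\tilde X$ with $b(\gamma(t))=t$. So $\gamma$ is a line.

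By the splitting theorem [Gig13], $\tilde X=\mathbb R\times Y$ for an $\mathrm{RCD}(0,n-1)$ space $Y$, with $\gamma(t)=(t,y_0)$. A $1$-Lipschitz function that equals $t$ on this line equals $t$ everywhere. Hence $(0,D)\times Y\subset X^0\subset[0,D]\times Y$. Since $X^0$ is closed, $X^0=[0,D]\times Y$. ∎
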